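# Characteristic factors for polynomial ergodic averages of nilpotent group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_1,\dots,T_\ell$ generate a nilpotent group of any step, and let $p_1,\dots,p_\ell$ be integer polynomials that are linearly independent modulo constants. We prove that the rational Kronecker factors of the $T_i$ are characteristic for the averages of $T_1^{p_1(n)}f_1\cdots T_\ell^{p_\ell(n)}f_\ell$. This settles conjectures of Koutsogiannis, Kuca and Sun on joint ergodicity and on Khintchine-type recurrence. For pairwise independent polynomials, we prove that the infinite-step Host–Kra factors of the $T_i$ are characteristic.

## 1. Introduction

Let $T_1,\dots,T_\ell$ be invertible measure preserving transformations of a standard probability space $(X,\mathcal X,\mu)$ that generate a nilpotent group, and write $Tf=f\circ T$. Let $p_1,\dots,p_\ell\in\mathbb Z[n]$, where $n=(n_1,\dots,n_d)$. For bounded $f_i$, the limit
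$$L(f_1,\dots,f_\ell)=\operatorname{Av}_n\,T_1^{p_1(n)}f_1\cdots T_\ell^{p_\ell(n)}f_\ell$$
exists in $L^2$ [W, ZK]. Here $\operatorname{Av}_n$ denotes the common limit of the averages along all Følner sequences in $\mathbb Z^d$.

Write $E_{\mathcal A}$ for conditional expectation. The σ-algebras $\mathcal Y_1,\dots,\mathcal Y_\ell$ are *characteristic* if $L$ is unchanged when each $f_i$ is replaced by $E_{\mathcal Y_i}f_i$. Let $\mathcal I(T)$ be the invariant σ-algebra of $T$, let $\mathcal Z_s(T)$ be its Host–Kra factors, and put
$$\mathcal K_{\rm rat}(T)=\bigvee_{r\ge1}\mathcal I(T^r),\qquad \mathcal Z_\infty(T)=\bigvee_{s}\mathcal Z_s(T).$$
Polynomials are *independent* if no nontrivial linear combination of them is constant.

### Previous results

The following results concern $d=1$.

* Chu, Frantzikinakis and Host [CFH] treated commuting $T_i$ and polynomials of distinct degrees. They proved that $L$ exists and that the $\mathcal Z_s(T_i)$ are characteristic for some $s$. They also proved Khintchine-type recurrence for monomials. In the same setting, Kosz, Mirek, Peluse, Wan and Wright [KMPWW] proved pointwise convergence.
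* For commuting $T_i$, Frantzikinakis and Kuca [FKu, Theorems 2.8 and 2.10] showed that the $\mathcal Z_s(T_i)$ are characteristic for pairwise independent polynomials, and the $\mathcal K_{\rm rat}(T_i)$ for independent ones.
* The best noncommutative results are due to Koutsogiannis, Kuca and Sun [KKS]. For **2-step** nilpotent groups and **distinct degrees**, they proved that the $\mathcal Z_s(T_i)$ are characteristic, and that $L=\prod\int f_i$ when the $T_i$ are totally ergodic. They obtained Khintchine-type recurrence for 2-step groups and monomials. They conjectured the last two statements for all nilpotent groups and all independent polynomials [KKS, Conjectures 1.7 and 1.10], and proved the first of these conjectures for nilsystems.

### New results

**Theorem A.** *If $T_1,\dots,T_\ell$ generate a nilpotent group and $p_1,\dots,p_\ell$ are independent, then the factors $\mathcal K_{\rm rat}(T_i)$ are characteristic. In particular, if the $T_i$ are totally ergodic, then $L(f_1,\dots,f_\ell)=\prod_i\int f_i\,d\mu$.*

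This proves [KKS, Conjecture 1.7], in a stronger form that needs no ergodicity and allows several variables.

**Corollary B.** *Assume in addition that for every $r\ge 1$ the $p_i$ have a common root modulo $r$, as happens when all $p_i(0)=0$. Then for all $A\in\mathcal X$ and $\varepsilon>0$ the set*
$$\{n\in\mathbb Z^d:\ \mu(A\cap T_1^{-p_1(n)}A\cap\dots\cap T_\ell^{-p_\ell(n)}A)>\mu(A)^{\ell+1}-\varepsilon\}$$
*is syndetic.*

Finite cyclic rotations show that the condition on roots is necessary. With this necessary condition understood, Corollary B and the correspondence principle give [KKS, Conjecture 1.10].

**Theorem C.** *If $T_1,\dots,T_\ell$ generate a nilpotent group and the $p_i$ are nonconstant and pairwise independent, then the factors $\mathcal Z_\infty(T_i)$ are characteristic.*

In contrast with the commuting case, $\infty$ cannot be replaced by a number depending only on the polynomials (Example 6.1). We do not decide whether it can be replaced by a number that also depends on the step of the group.

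Theorem C follows from a result on general *polynomial maps* $g(n)=\gamma_1^{q_1(n)}\cdots\gamma_r^{q_r(n)}$, where $\gamma_j\in G$ and $q_j\in\mathbb Z[n]$.

**Theorem D.** *Let a finitely generated torsion-free nilpotent group $G$ act on $(X,\mathcal X,\mu)$, not necessarily faithfully, and let $t\in G$. Let $g_1,\dots,g_\ell:\mathbb Z^d\to G$ be polynomial maps with $g_i(0)=1$. Suppose that for each $i$ the group generated by $g_i(\mathbb Z^d)$ contains a nonzero power of $t$. Then $\operatorname{Av}_n\prod_i g_i(n)f_i$ is $\mathcal Z_\infty(t)$-measurable for all bounded $f_i$.*

### Method

We use no PET induction in the nilpotent group. We first prove a relative independence theorem for compact extensions (§4). It yields one tower of invariant factors, along which the limits in Theorem D are relatively compact for $t$ at every step (§5). We use this tower twice. Over the ring $\mathbb Z[z_1,z_2,\dots]$ it gives Theorem D (§6). Over $\mathbb Z$ it gives an ordinal-valued level for polynomial phases, and descent on this level proves Theorem A (§7).

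Several ideas are borrowed. The compact/mixing dichotomy is that of Furstenberg and Zimmer. Primitive extensions go back to Furstenberg and Katznelson (see [Fu]), and to Leibman [L1] for nilpotent groups. Linearizing polynomial maps in a semidirect product is familiar from the theory of nilmanifolds [L3]. The link between a uniform form of relative compactness and uniformity norms appears in work of Tao [Ta] and Szegedy [Sz]. The reduction to polynomial phases follows [FKr, CFH]; see [Liu] for a recent use in the commuting case.

## 2. Quoted results

We write $e(\theta)=e^{2\pi i\theta}$. No ergodicity is assumed in (F1)–(F4).

**(F1)** [W, ZK] For polynomial maps $g_i$ into a nilpotent group acting on $X$, the sequence $\Psi(n)=\prod_i g_i(n)f_i$ has an average in $L^2$. Equivalently, $N^{-d}\sum_{h\in[1,N]^d}\Psi(n+h)\to\operatorname{Av}\Psi$ uniformly in $n\in\mathbb Z^d$.

**(F2)** [HK; CFH, §2.2 and Proposition 3.2] For bounded $f$, we have $E_{\mathcal Z_{s-1}(T)}f=0$ if and only if the Host–Kra seminorm $\|f\|_{U^s(T)}$ vanishes. The functions
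$$\operatorname{Av}_{h\in\mathbb Z^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}T^{\omega\cdot h}f\qquad(f\text{ real and bounded})$$
generate $\mathcal Z_{s-1}(T)$. We also use the Gowers–Cauchy–Schwarz inequality for these seminorms.

**(F3)** [L2] Suppose $q_1,\dots,q_r\in\mathbb Z[n_1,\dots,n_d]$ and their pairwise differences are nonconstant. If $E_{\mathcal Z_\infty(T)}f_1=0$, then $\operatorname{Av}_n\prod_jT^{q_j(n)}f_j=0$. The nonergodic case follows by ergodic decomposition.

**(F4)** [CFH, Proposition 3.1] A *nilsequence* is a uniform limit of sequences $F(\tau^my)$, with $F$ continuous and $\tau$ a translation on nilmanifolds of a fixed step. Every real $\mathcal Z_s(T)$-measurable $f$ with $|f|\le1$ is an $L^1$ limit of real functions $f'$ with $|f'|\le1$ such that $(f'(T^mx))_{m\in\mathbb Z}$ is a nilsequence for almost every $x$.

The cited statement has $m\in\mathbb N$. By recurrence, a one-sided nilsequence has a unique two-sided extension, so applying it at all $T^{-j}x$ gives the form above.

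**(F5)** (a) A topological factor of an inverse limit of minimal $s$-step nilsystems is again such an inverse limit [HKM, HK2].

(b) A minimal nilsystem $(Y,\tau)$ has finitely many components, which are permuted cyclically. If their number divides $r$, then each is a minimal nilsystem for $\tau^r$.

(c) A connected nilmanifold $Y=H/\Lambda$ has the factor torus $[H^\circ,H^\circ]\backslash Y$, on which translations act by unipotent affine maps [FKr]. Let $Y_i$ be connected and $q_i\in\mathbb Z[n]$. Then $(\tau_i^{q_i(n)}y_i)_i$ is equidistributed in $\prod Y_i$ along all Følner sequences if and only if its image in the product of these tori is [L3]. See also [CFH, §7.1].

## 3. Relative compactness

In §§3–5 the probability space is arbitrary. Groups act on the left by integral-preserving $*$-automorphisms of $L^\infty$, and σ-algebras are taken modulo null sets.

For $\mathcal B,\mathcal C\supset\mathcal A$, write $\mathcal B\perp_{\mathcal A}\mathcal C$ for relative independence, that is, $E_{\mathcal C}F=E_{\mathcal A}F$ for all $F\in L^2(\mathcal B)$. This relation is symmetric. For $\mathcal A\subset\mathcal A'\subset\mathcal A''$,
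$$\mathcal B\perp_{\mathcal A}\mathcal A'\ \text{ and }\ \mathcal B\vee\mathcal A'\perp_{\mathcal A'}\mathcal A''\quad\Longrightarrow\quad\mathcal B\perp_{\mathcal A}\mathcal A''.\tag{1}$$

Let a group $U$ preserve $\mathcal A$. Consider the $F\in L^2$ such that for every $\varepsilon>0$ there is a finite measurable partition $\mathcal P$ with
$$\operatorname{dist}\big(uF,\ L^2(\mathcal A\vee\mathcal P)\big)<\varepsilon\quad\text{for all }u\in U.\tag{2}$$
They form a closed subspace that contains $L^2(\mathcal A)$ and is stable under complex conjugation and $F\mapsto|F|$. Hence this subspace is the $L^2$ space of a σ-algebra, which we call $C_U(\mathcal A)$.

This σ-algebra is $U$-invariant and contains the $U$-invariant sets. It increases with $\mathcal A$ and decreases with $U$, and $\gamma C_U(\mathcal A)=C_{\gamma U\gamma^{-1}}(\gamma\mathcal A)$. If $|F|\le1$, the approximant in (2) can be written as $\sum_{P\in\mathcal P}a_P1_P$ with $\mathcal A$-measurable $|a_P|\le1$.

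**Lemma 3.1.** *Let $\mathcal A\subset\mathcal B$ be $U$-invariant, and put $\mathcal C=C_U(\mathcal A)$.*

(a) *A bounded $F$ satisfies $E_{\mathcal C}F=0$ if and only if*
$$\inf\sum_{i,j}\lambda_i\lambda_j\big\|E_{\mathcal A}(u_iF\cdot\overline{u_jF})\big\|_2^2=0,\tag{3}$$
*where the infimum is over finite families $u_i\in U$ and probability vectors $(\lambda_i)$.*

(b) *$E_{\mathcal B}$ and $E_{\mathcal C}$ commute. For bounded $(\mathcal B\cap\mathcal C)$-measurable $F$, the partition in (2) can be taken in $\mathcal B$.*

(c) *If $\mathcal A'\supset\mathcal A$ is $U$-invariant and $\mathcal B\perp_{\mathcal A}\mathcal A'$, then $E_{C_U(\mathcal A')}=E_{\mathcal C}$ on $L^2(\mathcal B)$.*

(d) *If a group $V$ preserves $\mathcal A$ and normalizes $U$, then $C_U(\mathcal A)\cap C_V(\mathcal A)\subset C_{UV}(\mathcal A)$.*

*Proof.* (a) Let $\mathcal H$ be the Hilbert space obtained from $L^\infty\otimes L^\infty$ and the positive semidefinite form
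$$\langle f\otimes g,f'\otimes g'\rangle=\int E_{\mathcal A}(f\bar f')\,E_{\mathcal A}(g\bar g')\,d\mu.$$
The group $U$ acts unitarily on $\mathcal H$. The sum in (3) is $\|\zeta\|^2$, where $\zeta=\sum\lambda_iu_i(F\otimes\bar F)$.

Assume (3). Let $F'$ be $\mathcal C$-measurable with $|F'|\le1$, and choose $\mathcal P$ as in (2) for $F'$. For every $u\in U$,
$$|\langle F,F'\rangle|=|\langle uF,uF'\rangle|\le\varepsilon\|F\|_2+\sum_{P\in\mathcal P}\|E_{\mathcal A}(1_P\,uF)\|_2 .$$
Also $\sum_i\lambda_i\|E_{\mathcal A}(1_Pu_iF)\|_2^2=\langle\zeta,1_P\otimes1_P\rangle\le\|\zeta\|$. Averaging over the $u_i$ and using (3) gives $|\langle F,F'\rangle|\le\varepsilon\|F\|_2$. Thus $E_{\mathcal C}F=0$.

For the converse, define $(f\otimes g)*F=f\,E_{\mathcal A}(gF)$ and extend linearly. Then $\langle K*F,\psi\rangle=\langle K,\psi\otimes\bar F\rangle$. Hence $\|K*F\|_2\le\|K\|\,\|F\|_\infty$, and the operation extends to all $K\in\mathcal H$.

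Let $K$ be the element of least norm in the closed convex hull of the orbit of $F\otimes\bar F$. It is invariant, so $u(K*F)=K*uF$. Approximating $K$ by a finite sum of tensors of simple functions shows that $K*F$ satisfies (2). So if $E_{\mathcal C}F=0$, then
$$\|K\|^2=\langle K,F\otimes\bar F\rangle=\langle K*F,F\rangle=0,$$
which is (3).

(b) Let $F$ be $\mathcal C$-measurable with $|F|\le1$. Then $uE_{\mathcal B}F=E_{\mathcal B}uF$ is within $\varepsilon$ of $\sum_Pa_PE_{\mathcal B}1_P$. Approximate the finitely many functions $E_{\mathcal B}1_P$ uniformly by $\mathcal B$-measurable simple functions. This shows that $E_{\mathcal B}F$ satisfies (2) with partitions in $\mathcal B$. In particular $E_{\mathcal B}$ preserves $L^2(\mathcal C)$, so the two projections commute.

(c) Let $F\in L^\infty(\mathcal B)$. By (b), $F'=F-E_{\mathcal C}F$ is $\mathcal B$-measurable. So the sums in (3) for $F'$ are the same over $\mathcal A$ and over $\mathcal A'$. By (a), $E_{C_U(\mathcal A')}F'=0$. Since $\mathcal C\subset C_U(\mathcal A')$, the claim follows.

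(d) Let $F$ be measurable for both σ-algebras, with $|F|\le1$. Since $C_U(\mathcal A)$ is $V$-invariant, (b) gives a partition $\mathcal P\subset C_U(\mathcal A)$ satisfying (2) for $F$ and $V$. Choose a partition satisfying (2) for $U$ and all the $1_P$, with error $\varepsilon/|\mathcal P|$. It satisfies (2) for $F$ and $UV$ with error $2\varepsilon$. ∎

By (a), the condition $E_{C_U(\mathcal A)}F=0$ is unaffected by passing to an extension of the system.

## 4. An independence theorem

Let $R$ be an integral domain of characteristic zero, with fraction field $\mathbb K$. We will use $R=\mathbb Z$ and $R=\mathbb Z[z_1,z_2,\dots]$.

A *lattice* in a finite-dimensional $\mathbb K$-space is the $R$-span of a basis. A *neighbourhood* is a set containing a lattice. Clearing denominators shows that the preimage of a neighbourhood under a polynomial map vanishing at $0$ is a neighbourhood. In particular, neighbourhoods are stable under finite intersections and restriction to subspaces.

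Let $\mathfrak g$ be a finite-dimensional nilpotent Lie algebra over $\mathbb K$, and let $\exp\mathfrak g$ be the group given by the Baker–Campbell–Hausdorff formula. Call a subgroup $\Gamma$ *open* if $\log\Gamma$ is a neighbourhood. For every lattice $\Lambda$, the set $\exp(a\Lambda)$ is an open subgroup once $a\in R\setminus\{0\}$ is sufficiently divisible, again by clearing denominators.

Write $\mathfrak n(\mathfrak k)$ for the normalizer of a subalgebra $\mathfrak k$. We use two standard facts:

* every proper subalgebra lies in an ideal of codimension one;
* $\exp w$ normalizes $\mathfrak k$ if and only if $w\in\mathfrak n(\mathfrak k)$.

Fix an action of an open subgroup $\Gamma$. For a subalgebra $\mathfrak l$, put $\Gamma_{\mathfrak l}=\Gamma\cap\exp\mathfrak l$. For $\Gamma_{\mathfrak l}$-invariant $\mathcal A$, define
$$C_{\mathfrak l}(\mathcal A)=\bigvee\{C_U(\mathcal A):\ U\subset\Gamma\text{ is an open subgroup of }\exp\mathfrak l\}.$$
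This is a directed join, and it does not change if $\Gamma$ is replaced by a smaller open subgroup. It decreases as $\mathfrak l$ grows, and $C_{\{0\}}(\mathcal A)=\mathcal X$. By martingale convergence, Lemma 3.1(c) and the commutation in Lemma 3.1(b) also hold for $C_{\mathfrak l}$.

For $v\ne0$, abbreviate $\Gamma_{\mathbb Kv}$ and $C_{\mathbb Kv}$ to $\Gamma_v$ and $C_v$. For $S\subset\mathfrak g\setminus\{0\}$, put
$$J(S;\mathcal A)=\mathcal A\vee\bigvee_{v\in S}C_v(\mathcal A).$$

Say that $\mathcal B\supset\mathcal A$ is *$v$-mixing over $\mathcal A$* if $\mathcal B\perp_{\mathcal A}C_v(\mathcal A)$. For $\Gamma$-invariant $\mathcal A$, say that $\mathcal B\supset\mathcal A$ is *$\mathfrak k$-primitive over $\mathcal A$* (for $\Gamma$) if:

* **(P1)** $\mathcal B\subset C_{\Gamma_{\mathfrak k}}(\mathcal A)$, and $\mathcal B$ is $\Gamma_{\mathfrak n(\mathfrak k)}$-invariant;
* **(P2)** $\mathcal B$ is $v$-mixing over $\mathcal A$ for all $v\in\mathfrak n(\mathfrak k)\setminus\mathfrak k$.

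**Lemma 4.1.**

(a) *Let $\mathcal A,\mathcal A',\mathcal B$ be $\Gamma_v$-invariant, with $\mathcal B\perp_{\mathcal A}\mathcal A'$. If $\mathcal B$ is $v$-mixing over $\mathcal A$, then $\mathcal B\vee\mathcal A'$ is $v$-mixing over $\mathcal A'$.*

(b) *Assume (P1), and let $v\in\mathfrak n(\mathfrak k)\setminus\mathfrak k$. Then $\mathcal B$ is $v$-mixing over $\mathcal A$ if and only if $\mathcal B\cap C_{\mathfrak k+\mathbb Kv}(\mathcal A)=\mathcal A$. In particular, this property depends only on $v$ modulo $\mathfrak k$.*

*Proof.* (a) For $a'\in L^\infty(\mathcal A')$ and $F\in L^\infty(\mathcal B)$, Lemma 3.1(c) gives $E_{C_v(\mathcal A')}(a'F)=a'E_{\mathcal A}F$. This function is $\mathcal A'$-measurable.

(b) Necessity follows from $C_{\mathfrak k+\mathbb Kv}\subset C_v$. For sufficiency, let $V\subset\Gamma_v$ be open in $\exp(\mathbb Kv)$. The group $\Gamma_{\mathfrak k}V$ is open in $\exp(\mathfrak k+\mathbb Kv)=\exp\mathfrak k\rtimes\exp(\mathbb Kv)$, because the two coordinates of this semidirect product are polynomial. Lemma 3.1(d) gives $\mathcal B\cap C_V(\mathcal A)=\mathcal A$. Lemma 3.1(b) then gives $E_{C_V(\mathcal A)}E_{\mathcal B}=E_{\mathcal A}$. Take the limit over $V$. ∎

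**Lemma 4.2.** *Let $\mathcal A\subset\mathcal B$ be $\Gamma$-invariant, and let $S\subset\mathfrak g\setminus\{0\}$ be $\operatorname{Ad}\Gamma$-invariant. If $\mathcal B$ is $v$-mixing over $\mathcal A$ for all $v\in S$, then $\mathcal B\perp_{\mathcal A}J(S;\mathcal A)$.*

*Proof.* We induct on $\dim\mathfrak g$. In dimension at most one this is the definition. Otherwise, take $v_1,\dots,v_r\in S$ and proper ideals $\mathfrak h_j\ni v_j$. Define
$$\mathcal A_0=\mathcal A,\qquad\mathcal A_j=J(S\cap\mathfrak h_j;\mathcal A_{j-1}).$$
These σ-algebras are $\Gamma$-invariant.

Suppose $\mathcal B\perp_{\mathcal A}\mathcal A_{j-1}$. By Lemma 4.1(a), $\mathcal B\vee\mathcal A_{j-1}$ is $v$-mixing over $\mathcal A_{j-1}$ for all $v\in S$. The lemma for $\mathfrak h_j$ gives $\mathcal B\vee\mathcal A_{j-1}\perp_{\mathcal A_{j-1}}\mathcal A_j$, and (1) gives $\mathcal B\perp_{\mathcal A}\mathcal A_j$.

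Thus $\mathcal B\perp_{\mathcal A}\mathcal A_r$. Since $\mathcal A_r$ contains every $C_{v_j}(\mathcal A)$ and the finite family $(v_j)$ was arbitrary, we are done. ∎

The next result does not require $\mathcal B$ to be $\Gamma$-invariant. It assumes mixing only in the directions that normalize $\mathfrak k$.

**Theorem 4.3.** *If $\mathcal B$ is $\mathfrak k$-primitive over $\mathcal A$, then $\mathcal B\perp_{\mathcal A}J(\mathfrak g\setminus\mathfrak k;\mathcal A)$.*

*Proof.* We induct on $\dim\mathfrak g$. If $\mathfrak n(\mathfrak k)=\mathfrak g$, apply Lemma 4.2. Otherwise, choose a proper ideal $\mathfrak h\supset\mathfrak n(\mathfrak k)$.

*Step 1: the conjugates of $\mathcal B$ are independent.* Let $\mathcal O$ be the $\operatorname{Ad}\Gamma$-orbit of $\mathfrak k$. For $\mathfrak c=\operatorname{Ad}(\gamma)\mathfrak k$, put $\mathcal B_{\mathfrak c}=\gamma\mathcal B$. This is well defined by (P1), and it is $\mathfrak c$-primitive over $\mathcal A$. Since $\mathfrak n(\mathfrak c)\subset\mathfrak h$, the theorem for $\mathfrak h$ gives $\mathcal B_{\mathfrak c}\perp_{\mathcal A}J(\mathfrak h\setminus\mathfrak c;\mathcal A)$.

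Every other $\mathfrak c'\in\mathcal O$ has the same dimension as $\mathfrak c$, so it contains some $v\in\mathfrak h\setminus\mathfrak c$. Then $\mathcal B_{\mathfrak c'}\subset C_v(\mathcal A)$. Therefore
$$\mathcal B_{\mathfrak c}\perp_{\mathcal A}\bigvee_{\mathfrak c'\ne\mathfrak c}\mathcal B_{\mathfrak c'}.\tag{4}$$

*Step 2: the directions outside $\mathfrak h$.* The σ-algebra $\mathcal B^*=\bigvee_{\mathfrak c}\mathcal B_{\mathfrak c}$ is $\Gamma$-invariant. By (4), the space $L^2(\mathcal B^*)\ominus L^2(\mathcal A)$ is the closed span of the products $F=\prod_{\mathfrak c\in O}F_{\mathfrak c}$, where $O\subset\mathcal O$ is finite and nonempty, $F_{\mathfrak c}\in L^\infty(\mathcal B_{\mathfrak c})$, and $E_{\mathcal A}F_{\mathfrak c}=0$.

Let $v\notin\mathfrak h$. Then $v$ normalizes no member of $\mathcal O$, so the torsion-free group $\Gamma_v$ acts freely on $\mathcal O$. Hence $uO\ne u'O$ for distinct $u,u'\in\Gamma_v$, and (4) gives $E_{\mathcal A}(uF\cdot\overline{u'F})=0$. Open subgroups of $\exp(\mathbb Kv)$ are infinite, so (3) holds for each one contained in $\Gamma$. Thus $\mathcal B^*$ is $v$-mixing over $\mathcal A$. By Lemma 4.2,
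$$\mathcal B\perp_{\mathcal A}\mathcal A',\qquad\text{where }\mathcal A'=J(\mathfrak g\setminus\mathfrak h;\mathcal A).$$

*Step 3: the directions inside $\mathfrak h$.* The σ-algebra $\mathcal A'$ is $\Gamma$-invariant. By Lemma 4.1(a), $\mathcal B\vee\mathcal A'$ is $\mathfrak k$-primitive over $\mathcal A'$. The theorem for $\mathfrak h$, together with (1), gives $\mathcal B\perp_{\mathcal A}J(\mathfrak h\setminus\mathfrak k;\mathcal A')$. The last σ-algebra contains $J(\mathfrak g\setminus\mathfrak k;\mathcal A)$. ∎

## 5. A tower adapted to polynomial averages

### Sequence spaces

Let $I$ be an abelian group with an invariant mean $\mathsf m$. The bounded maps $\Phi:I\to L^\infty(X)$ form a commutative $C^*$-algebra with the state $\Phi\mapsto\mathsf m_n\int\Phi(n)\,d\mu$. By the Gelfand and Riesz theorems, they are represented as functions on a probability space $X^I$, and they are dense in $L^2(X^I)$. State-preserving automorphisms of the algebra act on $X^I$.

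We identify functions on $X$ with constant sequences. For $\mathcal A\subset\mathcal X$, let $\mathcal A^I$ be the σ-algebra generated by the $L^\infty(\mathcal A)$-valued sequences. Testing against such sequences gives $(E_{\mathcal A^I}\Phi)(n)=E_{\mathcal A}(\Phi(n))$. In particular,
$$\mathcal X\perp_{\mathcal A}\mathcal A^I.\tag{5}$$

### Dual functions

Keep the setting of §4. Consider maps $g:R^d\to\Gamma$ of the form $g(n)=\exp q(n)$, with $q\in\mathfrak g[n_1,\dots,n_d]$ and $q(0)=0$. Let $\mathfrak l(g)$ be the Lie subalgebra generated by the coefficients of $q$.

For $v\ne0$, a *$v$-dual function* is a weak mean
$$D=\mathsf m_n\prod_{i=1}^rg_i(n)f_i,\qquad\text{with }v\in\mathfrak l(g_i)\text{ for all }i.\tag{6}$$
Here $d\geq1$ and $r\geq0$ are arbitrary, the $f_i$ are bounded, and $\mathsf m$ is any invariant mean on $R^d$.

These functions are closed under complex conjugation. They are closed under products, by using the iterated mean on $R^{d+d'}$. They are closed under $\Gamma_v$, because $\mathfrak l(\gamma g\gamma^{-1})=\operatorname{Ad}(\gamma)\mathfrak l(g)$. So they generate a $\Gamma_v$-invariant σ-algebra $\mathcal E_v$, and their span is dense in $L^2(\mathcal E_v)$.

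**Proposition 5.1.** *Let $\mathcal A$ be $\Gamma$-invariant. Let $\mathfrak l$ be a subalgebra such that $C_{\mathfrak l'}(\mathcal A)=\mathcal A$ for all subalgebras $\mathfrak l'\supsetneq\mathfrak l$. Then for every $v\notin\mathfrak l$,*
$$C_{\mathfrak l}(\mathcal A)\perp_{\mathcal A}\ \mathcal E_v\vee J(\mathfrak g\setminus\mathfrak l;\mathcal A).$$

*Proof.* Every open subgroup of $\exp\mathfrak l$ contains $\Delta_{\mathfrak l}$ for some open $\Delta\subset\Gamma$. Indeed, take $\Delta=\exp(a\Lambda)$, where $\Lambda$ is spanned by a basis extending a basis of $\mathfrak l$.

So fix such a $\Delta$ and put $\mathcal B=C_{\Delta_{\mathfrak l}}(\mathcal A)$. It suffices to prove
$$\int F\,F'\,D\,d\mu=0\tag{7}$$
whenever $F\in L^\infty(\mathcal B)$, $E_{\mathcal A}F=0$, $F'\in L^\infty(J(\mathfrak g\setminus\mathfrak l;\mathcal A))$, and $D$ is as in (6). By Lemma 4.1(b), $\mathcal B$ is $\mathfrak l$-primitive over $\mathcal A$ for $\Delta$.

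*Step 1: linearization.* Let $\mathfrak g=\mathfrak g_1\supset\mathfrak g_2\supset\cdots$ be the lower central series, and let $\kappa$ bound the degrees of the $\log g_i$. Put
$$\mathfrak p=\sum_j\mathfrak g_j\otimes\mathbb K[n]_{\deg\le j\kappa},\qquad\tilde{\mathfrak g}=\mathfrak p\rtimes\mathbb K^d,$$
where $h\in\mathbb K^d$ acts as the directional derivative $\partial_h$.

This finite-dimensional Lie algebra is nilpotent. To see this, give weight $j(\kappa+1)-|\alpha|\geq1$ to $\mathfrak g_j\otimes n^\alpha$ and weight $1$ to $\partial_h$. This defines a finite filtration in which brackets add weights.

We regard $\mathfrak g$ as the constants in $\mathfrak p$. Elements of $\exp\tilde{\mathfrak g}$ are uniquely of the form $g\sigma_h$, with $g\in\exp\mathfrak p$ and $\sigma_h=\exp\partial_h$. We have $\sigma_hg\sigma_h^{-1}=g(\cdot+h)$. The subgroup
$$\tilde\Gamma=\{g\sigma_h:\ g(R^d)\subset\Gamma,\ h\in R^d\}$$
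is open, because a polynomial with coefficients in a lattice maps $R^d$ into that lattice. Define the open subgroup $\tilde\Delta$ in the same way.

Take $I=R^d$ with the mean from (6). Then $\tilde\Gamma$ acts on $X^I$ by
$$(g\sigma_h\Phi)(n)=g(n)\Phi(n+h),$$
and it preserves $\tilde{\mathcal A}=\mathcal A^I$.

*Step 2: a primitive extension.* Put
$$\mathfrak k=(\mathfrak p\cap\mathfrak l[n])\rtimes\mathbb K^d,\qquad\tilde{\mathcal B}=\mathcal B\vee\tilde{\mathcal A}.$$
We claim that $\tilde{\mathcal B}$ is $\mathfrak k$-primitive over $\tilde{\mathcal A}$ for $\tilde\Delta$.

If $q\in\mathfrak p$ normalizes $\mathfrak k$, then all $\partial_hq$ lie in $\mathfrak l[n]$, so $q-q(0)\in\mathfrak k$. Then $q(0)$ normalizes $\mathfrak k\cap\mathfrak g=\mathfrak l$. Conversely, $\mathfrak n(\mathfrak l)$ normalizes $\mathfrak k$. Hence
$$\mathfrak n(\mathfrak k)=\mathfrak k+\mathfrak n(\mathfrak l),\qquad\tilde\Delta_{\mathfrak n(\mathfrak k)}=\tilde\Delta_{\mathfrak k}\,\Delta_{\mathfrak n(\mathfrak l)}.\tag{8}$$
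The second identity comes from writing $g\sigma_h=(g\,g(0)^{-1}\sigma_h)\,g(0)$.

Let $f\in L^\infty(\mathcal B)$. By Lemma 3.1(b), choose a partition $\mathcal P\subset\mathcal B$ satisfying (2) for $f$ and $\Delta_{\mathfrak l}$. For $g\sigma_h\in\tilde\Delta_{\mathfrak k}$, the function $g\sigma_hf$ is the sequence $n\mapsto g(n)f$, with all $g(n)\in\Delta_{\mathfrak l}$. It is therefore within $\varepsilon$ of $L^2(\tilde{\mathcal A}\vee\mathcal P)\subset L^2(\tilde{\mathcal B})$. This shows that $\tilde{\mathcal B}\subset C_{\tilde\Delta_{\mathfrak k}}(\tilde{\mathcal A})$ and that $\tilde{\mathcal B}$ is $\tilde\Delta_{\mathfrak k}$-invariant. With (8), we obtain (P1).

By (5) and Lemma 4.1(a), $\tilde{\mathcal B}$ is $w$-mixing over $\tilde{\mathcal A}$ for all $w\in\mathfrak n(\mathfrak l)\setminus\mathfrak l$. Now (8) and Lemma 4.1(b) give (P2).

*Step 3: conclusion.* Theorem 4.3 gives $\tilde{\mathcal B}\perp_{\tilde{\mathcal A}}\tilde J$, where $\tilde J=J(\tilde{\mathfrak g}\setminus\mathfrak k;\tilde{\mathcal A})$. The function $F'$ is $\tilde J$-measurable, because $\mathfrak g\setminus\mathfrak l\subset\tilde{\mathfrak g}\setminus\mathfrak k$.

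Let $\Phi_i(n)=g_i(n)f_i$. Since $v\in\mathfrak l(g_i)\setminus\mathfrak l$ and $R$ is infinite, there is $h\in R^d$ with $g_i(h)\notin\exp\mathfrak l$. Put $w=\operatorname{Ad}(g_i)\partial_h$, so that
$$\exp w=g_i\,g_i(\cdot+h)^{-1}\sigma_h.$$
Evaluating the polynomial part at $n=0$ shows that $w\notin\mathfrak k$. On the other hand, $\Phi_i$ is fixed by $\exp(aw)=g_i\sigma_{ah}g_i^{-1}$ for all $a\in R$. So $\Phi_i$ is measurable for $C_w(\tilde{\mathcal A})\subset\tilde J$.

The integral in (7) equals $\int_{X^I}FF'\prod_i\Phi_i$. It vanishes because $E_{\tilde{\mathcal A}}F=0$ by (5). ∎

**Theorem 5.2.** *There is a strictly increasing transfinite chain $(\mathcal A_\alpha)_{\alpha\le\eta}$ of $\Gamma$-invariant σ-algebras, with $\mathcal A_0$ trivial, $\mathcal A_\eta=\mathcal X$, and $\mathcal A_\alpha=\bigvee_{\beta<\alpha}\mathcal A_\beta$ at limit ordinals, such that*
$$E_{\mathcal A_{\alpha+1}}L^2(\mathcal E_v)\subset L^2(C_v(\mathcal A_\alpha))\qquad\text{for all }v\ne0\text{ and }\alpha<\eta.\tag{9}$$

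*Proof.* It suffices to construct the successor $\mathcal A^+$ of an invariant $\mathcal A\ne\mathcal X$. Let $r$ be the largest dimension of a subalgebra $\mathfrak l$ with $C_{\mathfrak l}(\mathcal A)\ne\mathcal A$. The zero subalgebra qualifies, so $r$ exists. Put
$$\mathcal A^+=\bigvee_{\dim\mathfrak l=r}C_{\mathfrak l}(\mathcal A),\qquad\mathcal A_v^+=\mathcal A\vee\bigvee_{\dim\mathfrak l=r,\ v\in\mathfrak l}C_{\mathfrak l}(\mathcal A)\ \subset\ C_v(\mathcal A).$$
Then $\mathcal A^+$ is invariant and strictly contains $\mathcal A$.

The space $L^2(\mathcal A^+)$ is the closed span of the products $F_0F_1\cdots F_m$, $m\geq0$, of bounded functions of the following kind:

* $F_0$ is $\mathcal A_v^+$-measurable;
* for $j\ge1$, $F_j$ is $C_{\mathfrak l_j}(\mathcal A)$-measurable and $E_{\mathcal A}F_j=0$, where the $\mathfrak l_j$ are distinct $r$-dimensional subalgebras not containing $v$.

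Suppose $m\ge1$. Every $r$-dimensional $\mathfrak l\ne\mathfrak l_1$ satisfies $C_{\mathfrak l}(\mathcal A)\subset J(\mathfrak g\setminus\mathfrak l_1;\mathcal A)$. So Proposition 5.1 for $\mathfrak l_1$ shows that the product is orthogonal to $L^2(\mathcal E_v\vee\mathcal A_v^+)$.

Hence, for $\phi\in L^2(\mathcal E_v)$, the function $\phi-E_{\mathcal A_v^+}\phi$ is orthogonal to all the products, including those with $m=0$. That is, $E_{\mathcal A^+}\phi=E_{\mathcal A_v^+}\phi$, which proves (9). ∎

**Corollary 5.3.** *If $\mathcal W$ is $\Gamma_v$-invariant and $C_v(\mathcal W)=\mathcal W$, then $\mathcal E_v\subset\mathcal W$.*

*Proof.* We show by induction that $E_{\mathcal A_\alpha}L^2(\mathcal E_v)\subset L^2(\mathcal W)$. This is clear for $\alpha=0$, and it passes to limit ordinals by martingale convergence.

Assume it for $\mathcal A=\mathcal A_\alpha$. Put $\mathcal A^+=\mathcal A_{\alpha+1}$ and $\mathcal A^-=\mathcal A\cap\mathcal W$. The hypothesis gives $\mathcal E_v\vee\mathcal A^-\perp_{\mathcal A^-}\mathcal A$. For $\phi\in L^2(\mathcal E_v)$, apply in turn (9) and parts (b), (c), (b) of Lemma 3.1:
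$$E_{\mathcal A^+}\phi=E_{C_v(\mathcal A)}E_{\mathcal A^+}\phi=E_{\mathcal A^+}E_{C_v(\mathcal A)}\phi=E_{\mathcal A^+}E_{C_v(\mathcal A^-)}\phi=E_{C_v(\mathcal A^-)}E_{\mathcal A^+}\phi.$$
Since $C_v(\mathcal A^-)\subset C_v(\mathcal W)=\mathcal W$, the induction is complete. ∎

## 6. Proofs of Theorems D and C

By Mal'cev's theory, a finitely generated torsion-free nilpotent group $G$ is an open subgroup, for $R=\mathbb Z$, of $\exp\mathfrak g_{\mathbb Q}$ for a rational nilpotent Lie algebra $\mathfrak g_{\mathbb Q}$. The logarithm of a polynomial map is a polynomial.

**Proof of Theorem D.** We may assume $t\ne1$. Put $v=\log t$ and $D=\operatorname{Av}_n\prod_ig_i(n)f_i$.

*Step 1: enlarging the ring.* Let $R=\mathbb Z[z_1,z_2,\dots]$ and $\mathfrak g=\mathfrak g_{\mathbb Q}\otimes\mathbb K$. Let $I=\bigoplus_{j\ge1}\mathbb Z$, with any invariant mean. Define
$$\Gamma=\{\exp q:\ q\in\mathfrak g_{\mathbb Q}[z_1,z_2,\dots],\ \exp q(z)\in G\text{ for all }z\in I\}.$$
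This subgroup is open, since it contains $\exp(R\Lambda)$ for any $\mathbb Z$-lattice $\Lambda\subset\log G$. It acts on $X^I$ by $(\gamma\Phi)(z)=\gamma(z)\Phi(z)$. We apply §5 to this action.

Each $g_i$ extends by substitution to a map $R^d\to\Gamma$. The hypothesis on $t$ gives $v\in\mathfrak l(g_i)$. For $n\in R^d$, the function $\Psi(n)=\prod_ig_i(n)f_i$ on $X^I$ is the sequence $z\mapsto\prod_ig_i(n(z))f_i$. By the uniformity in (F1),
$$\sup_{n\in R^d}\Big\|N^{-d}\sum_{h\in[1,N]^d}\Psi(n+h)-D\Big\|_{L^2(X^I)}\longrightarrow0 .$$
So every invariant mean of $\Psi$ over $R^d$ equals $D$. Thus $D$ is a $v$-dual function on $X^I$.

*Step 2: a factor with no compact extension.* Let $f\in L^\infty(X)$ be real, with $E_{\mathcal Z_\infty(t)}f=0$. For $q\in R$, write $t^q=\exp(qv)\in\Gamma$. Let $\mathcal N$ be the set of functions on $X^I$ of the form
$$F=\prod_{q\in\Theta}t^qf,$$
where $\Theta\subset R$ is a nonempty finite set of polynomials with zero constant term. Note that $f\in\mathcal N$.

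Each $F\in\mathcal N$ has integral zero. Indeed, adding one new variable to all $q\in\Theta$ leaves $\int\prod_qt^{q(z)}f\,d\mu$ unchanged, and then (F3) applies.

By Zorn's lemma and martingale convergence, there is a maximal $\Gamma_v$-invariant σ-algebra $\mathcal W$ on $X^I$ such that $E_{\mathcal W}F=0$ for all $F\in\mathcal N$. We claim that $C_v(\mathcal W)=\mathcal W$.

Let $F\in\mathcal N$ correspond to $\Theta$, and let $V\subset\Gamma_v$ be open in $\exp(\mathbb Kv)$. Then $V\supset t^{aR}$ for some nonzero $a\in R$. Choose distinct variables $y_1,y_2,\dots$ among the $z_j$ that occur neither in $a$ nor in $\Theta$. For $i\ne j$ the sets $\Theta+ay_i$ and $\Theta+ay_j$ are disjoint, so
$$t^{ay_i}F\cdot t^{ay_j}F\in\mathcal N.$$
Hence, with $u_i=t^{ay_i}$, all off-diagonal terms in (3) vanish over $\mathcal W$. Lemma 3.1(a) gives $E_{C_V(\mathcal W)}F=0$.

As $V$ was arbitrary, $E_{C_v(\mathcal W)}F=0$ for all $F\in\mathcal N$. Since $C_v(\mathcal W)$ is $\Gamma_v$-invariant, maximality proves the claim.

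*Step 3: conclusion.* By Corollary 5.3, $D$ is $\mathcal W$-measurable, so $\int fD\,d\mu=0$. This holds for every bounded real $f$ orthogonal to $\mathcal Z_\infty(t)$. Hence $D$ is $\mathcal Z_\infty(t)$-measurable. ∎

From now on, we replace $f_i$ by $T_i^{p_i(0)}f_i$ and assume $p_i(0)=0$ in Theorems A and C. We also regard the operators $T_i$ as the generators of a free nilpotent group $G$ of suitable step, acting possibly unfaithfully. This group is torsion-free.

**Proof of Theorem C.** By symmetry and multilinearity, it suffices to show that $L=L(f_1,\dots,f_\ell)$ vanishes when $E_{\mathcal Z_\infty(T_1)}f_1=0$. Put $f_0=\bar L$ and
$$g_0(n)=T_1^{-p_1(n)},\qquad g_i(n)=T_1^{-p_1(n)}T_i^{p_i(n)}\quad(2\le i\le\ell).$$
Then
$$\|L\|_2^2=\int f_1\cdot\operatorname{Av}_n\prod_{i\ne1}g_i(n)f_i\,d\mu.$$

The values of $g_0$ include a nonzero power of $T_1$. For $i\ge2$, the vectors $(-p_1(n),p_i(n))$ span $\mathbb Q^2$. So the group generated by the values of $g_i$ has finite-index image in the abelianization of $\langle T_1,T_i\rangle$. In a finitely generated nilpotent group, such a subgroup has finite index. It therefore contains a nonzero power of $T_1$. Theorem D with $t=T_1$ gives $L=0$. ∎

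**Example 6.1.** *No fixed $\mathcal Z_s$ is characteristic for $n^2,(n+1)^2,(n-1)^2$ in all nilpotent systems.*

Let $W$ be the space of real polynomials $Q(m)$ of degree at most $s+1$. Define linear maps $S,B$ of $W$ by
$$SQ=Q(\cdot+1),\qquad (BQ)(n^2)=Q((n+1)^2)+Q((n-1)^2).$$
In the monomial basis, $B$ is an integer triangular matrix with diagonal entries $2$. So $S$ and $T=B^{-1}SB$ are rational unitriangular matrices, and they generate a nilpotent group.

If $M$ is a common denominator of their entries, they preserve $\Lambda=\bigoplus_jM^j\mathbb Z\,m^j$ and act on the torus $W/\Lambda$. The characters $f(Q)=e(Q(0))$ and $f'(Q)=e(-(BQ)(0))$ satisfy
$$T^{n^2}f'\cdot S^{(n+1)^2}f\cdot S^{(n-1)^2}f=1\quad\text{for all }n.$$
Every $(s+1)$-fold multiplicative derivative of $f$ along nonzero powers of $S$ is a nontrivial character. Hence $\|f\|_{U^{s+1}(S)}=0$, that is, $E_{\mathcal Z_s(S)}f=0$.

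## 7. Proof of Theorem A

For $c=(c_1,\dots,c_k)\in\mathbb T^k$, put
$$Q_c(m)=\sum_{j=1}^kc_jm^j,\qquad\pi c=(c_2,\dots,c_k).$$
Define a unipotent automorphism $M$ of $\mathbb T^k$ by $Q_{Mc}(m)=Q_c(m+1)-Q_c(1)$. It induces an automorphism of the quotient $\pi(\mathbb T^k)$, and
$$(M^mc)_1=\sum_{j=1}^kj\,c_j\,m^{j-1}.\tag{10}$$

### 7.1. Levels

Apply Theorem 5.2 with $R=\mathbb Z$ and $\Gamma=G$. The ordinal $\eta$ is countable because $L^2(X)$ is separable.

Let $c$ be a measurable torus-valued map on a subset $A$ of $X$, or of an extension of $X$. For $\alpha\ge0$, say that $c$ has *level $\le\alpha$ on $A$* if, up to a null set, $A$ is a countable union of sets on each of which $c$ agrees with an $\mathcal A_\alpha$-measurable map. Say that $c$ has *level $\le-1$ on $A$* if it is torsion almost everywhere on $A$.

These conditions weaken as $\alpha$ increases, and each is preserved by integer linear combinations. If $Nc$ has level $\le\alpha$ for some integer $N\ne0$, then so does $c$, since division by $N$ has finitely many Borel branches.

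Let $T$ be one of the $T_i$. A *phase family for $T$* is a Borel set $\hat X\subset X\times\mathbb T^k$ whose fibres $\Sigma(x)$ are finite, nonempty, and satisfy $\Sigma(Tx)=M\Sigma(x)$.

**Lemma 7.1.** *Let $\mu(A)>0$, and let $c(x)\in\Sigma(x)$ be a measurable selection of level $\le\alpha$ on $A$, where $\alpha\ge0$. Then for some $-1\le\beta<\alpha$, the map $\pi c$ has level $\le\beta$ on a subset of $A$ of positive measure.*

*Proof.* Give $\hat X$ the measure $\hat\mu$ that projects to $\mu$ and is uniform on each fibre. It is preserved by $\hat T=T\times M$. Let $\xi:\hat X\to\mathbb T^k$ be the second coordinate.

Let $\Omega_\alpha$ be the largest set, modulo null sets, on which $\xi$ has level $\le\alpha$. Let $\Omega'_\beta$ be the largest set on which $\pi\xi$ has level $\le\beta$. These sets are $\hat T$-invariant, because $\xi\circ\hat T=M\xi$ and the tower is invariant.

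The graph of $c$ over $A$ has positive measure and lies in $\Omega_\alpha$. So it suffices to show that
$$\Omega=\Omega_\alpha\setminus\bigcup_{-1\le\beta<\alpha}\Omega'_\beta$$
is null. Fix an integer $q\ne0$, and put $\chi=1_\Omega\,e(q\xi_1)$, $F=E_{\mathcal X}\chi$ and $v=\log T$. We establish three properties of $F$.

(i) *$F$ is $\mathcal E_v$-measurable.* By (10), along each orbit $\chi$ is either zero or a polynomial phase of degree less than $k$. So for every $h\in\mathbb Z^k$, $\chi$ equals the product of the functions $\hat T^{\omega\cdot h}\chi$ over $\omega\in\{0,1\}^k\setminus\{0\}$, conjugated when $|\omega|$ is even. The Gowers–Cauchy–Schwarz inequality gives $|\int f\chi\,d\hat\mu|\le\|f\|_{U^k(T)}$ for $f\in L^\infty(X)$. By (F2), $F$ is $\mathcal Z_{k-1}(T)$-measurable, and $\mathcal Z_{k-1}(T)\subset\mathcal E_v$.

(ii) *$\int F\,d\mu=0$.* On $\Omega$, the point $\pi\xi$ is not torsion. By (10) and Weyl's theorem, the ergodic averages of $\chi$ tend to $0$.

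(iii) *$E_{C_v(\mathcal A_\beta)}F=0$ for $0\le\beta<\alpha$.* The atoms of the conditional law of $\pi\xi$ given $\mathcal A_\beta$ are covered by countably many $\mathcal A_\beta$-measurable maps $b_j$. Since $\Omega$ is disjoint from $\Omega'_\beta$, no difference $\pi\xi-b_j$ is torsion on a subset of $\Omega$ of positive measure. Let $\nu=\hat\mu\times_{\mathcal A_\beta}\hat\mu$. It follows that $\pi\xi(y)-\pi\xi(y')$ is not torsion for $\nu$-almost every $(y,y')$ with $y\in\Omega$.

By (10), Weyl's theorem and dominated convergence, for every $r\ge1$,
$$\int\Big|\frac1N\sum_{m=1}^N\chi(\hat T^{rm}y)\,\overline{\chi(\hat T^{rm}y')}\Big|^2d\nu\longrightarrow0.$$
This integral is the sum in (3) for $\chi$, with $u_m=\hat T^{rm}$ and equal weights. So $\chi$, and hence $F$, is orthogonal to $C_{\langle T^r\rangle}(\mathcal A_\beta)$ for every $r$. This proves (iii).

We deduce that $E_{\mathcal A_\alpha}F=0$. For $\alpha=0$ this is (ii). For limit $\alpha$ it follows from (iii) and martingale convergence. For $\alpha=\beta+1$, (i) and (9) show that $E_{\mathcal A_\alpha}F$ is $C_v(\mathcal A_\beta)$-measurable. By (iii) it is orthogonal to $F$, so it is zero.

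Consequently $\int_\Omega e(q(\xi_1-b))\,d\hat\mu=0$ for every $\mathcal A_\alpha$-measurable $b:X\to\mathbb T$ and every $q\ne0$. Averaging over $q\ge1$ gives $\hat\mu(\Omega\cap\{\xi_1=b\})=0$. Since $\Omega\subset\Omega_\alpha$ is covered by countably many such sets, it is null. ∎

**Proposition 7.2.** *Let $p_1,\dots,p_\ell$ be independent. For each $i$, let $c^{(i)}:X\to\mathbb T^k$ be a measurable selection from a phase family for $T_i$. Then the following holds for almost every $x$. If all coefficients of*
$$\sum_{i=1}^\ell Q_{c^{(i)}(x)}(p_i(n))\tag{11}$$
*are torsion, then all $c^{(i)}(x)$ are torsion.*

*Proof.* Suppose the implication fails on a set $A$ of positive measure. By independence, there are an integer $N\ge1$ and integer linear combinations $\lambda_i$ of coefficient functionals with $\lambda_i(p_{i'})=N\delta_{ii'}$. Applying $\lambda_i$ to (11) shows that
$$Nc_1^{(i)}+\sum_{i'}\sum_{j\ge2}\lambda_i(p_{i'}^{\,j})\,c_j^{(i')}\quad\text{is torsion on }A.\tag{12}$$

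Let $\alpha\ge0$ be least such that all $c^{(i)}$ have level $\le\alpha$ on a common subset of $A$ of positive measure. It exists because $\mathcal A_\eta=\mathcal X$. Apply Lemma 7.1 successively for $i=1,\dots,\ell$. We obtain $-1\le\beta<\alpha$ and a set $A'\subset A$ of positive measure on which all $\pi c^{(i)}$ have level $\le\beta$.

By (12), all $c_1^{(i)}$, and hence all $c^{(i)}$, have level $\le\beta$ on $A'$. If $\beta\ge0$, this contradicts the minimality of $\alpha$. If $\beta=-1$, it contradicts the choice of $A$. ∎

### 7.2. Nilsequences

Let $a$ be a real nilsequence, and put $a^{[r]}(m)=\operatorname{Av}_ja(m+rj)$. Call $c\in\mathbb T^k$ a *frequency* of $a$ if
$$\operatorname{Av}_m\,b(m)\,e(-Q_c(m))\ne0$$
for some finite, possibly empty, product $b$ of translates of $a$. These averages exist because they are averages of nilsequences.

Call $(a_1,\dots,a_\ell)$ *resonant* if, for some $k$, there are frequencies $c^{(i)}\in\mathbb T^k$ of $a_i$, not all torsion, such that all coefficients of $\sum_iQ_{c^{(i)}}(p_i(n))$ are torsion.

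**Lemma 7.3.** *If $(a_1,\dots,a_\ell)$ is not resonant, then*
$$\operatorname{Av}_n\prod_ia_i(p_i(n))=\lim_{r\to\infty}\operatorname{Av}_n\prod_ia_i^{[r!]}(p_i(n)).$$

*Proof.* The shift orbit closure of $a_i$ is a factor of an inverse limit of minimal nilsystems of bounded step. By (F5a), it is itself such an inverse limit. So $a_i$ is uniformly approximated by sequences $a_i'(m)=F_i(\tau_i^my_i)$, where $(Y_i,\tau_i)$ is a minimal nilsystem that is a factor of this orbit closure, and $y_i$ is the image of $a_i$. By the Stone–Weierstrass theorem, for every $F\in C(Y_i)$ the sequence $F(\tau_i^my_i)$ lies in the closed span of the products of translates of $a_i$.

It suffices to prove
$$\operatorname{Av}_n\prod_ia'_i(p_i(n))=\operatorname{Av}_n\prod_i(a'_i)^{[r]}(p_i(n))$$
whenever $r$ is divisible by the number of components of each $Y_i$. We do so on each residue class $n_0+r\mathbb Z^d$.

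On this class, $\tau_i^{p_i(n)}y_i$ stays in one component $Y_i'$. By (F5b) and unique ergodicity, $(a'_i)^{[r]}(p_i(n))$ is the mean of $F_i$ over $Y_i'$. So it is enough to show that $(\tau_i^{p_i(n)}y_i)_i$ is equidistributed in $\prod Y_i'$ along the class. By (F5c), we need only test products of characters $\chi_i$ of the factor tori, not all trivial.

View $\chi_i$ as a continuous function on $Y_i$ that vanishes off $Y_i'$. The action on the torus is unipotent affine. So on the progression $\{m:\tau_i^my_i\in Y_i'\}$ we have
$$\chi_i(\tau_i^my_i)=e\big(\theta_i+Q_{c^{(i)}}(m)\big)$$
for some $\theta_i$ and $c^{(i)}$. This sequence correlates with $e(Q_{c^{(i)}})$, so $c^{(i)}$ is a frequency of $a_i$.

If $\chi_i$ is nontrivial, then $c^{(i)}$ is not torsion. Otherwise $\chi_i$ would take finitely many values on a dense subset of the connected space $Y_i'$.

By nonresonance, $\sum_iQ_{c^{(i)}}(p_i(n))$ has an irrational coefficient, and its constant term is zero. By Weyl's theorem, $\prod_i\chi_i(\tau_i^{p_i(n)}y_i)$ has average zero on the class, as required. ∎

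### 7.3. Completion of the proofs

**Proof of Theorem A.** By multilinearity and Theorem C, we may assume that each $f_i$ is real, bounded by $1$, and $\mathcal Z_\infty(T_i)$-measurable. Here we use $\mathcal K_{\rm rat}(T_i)\subset\mathcal Z_\infty(T_i)$.

For functions bounded by $1$, we have
$$\|L(f_1,\dots,f_\ell)-L(f'_1,\dots,f'_\ell)\|_1\le\sum_i\|f_i-f_i'\|_1.$$
By martingale convergence and (F4), we may therefore assume that $a_{i,x}(m)=f_i(T_i^mx)$ is a nilsequence for every $x$, after discarding a $G$-invariant null set.

We claim that $(a_{1,x},\dots,a_{\ell,x})$ is nonresonant for almost every $x$. Take $k\ge1$, a rational $\delta>0$, and a finite product $\psi$ of $T_i$-translates of $f_i$. Put
$$\Sigma(x)=\{0\}\cup\{c\in\mathbb T^k:\ |\operatorname{Av}_m\psi(T_i^mx)\,e(-Q_c(m))|>\delta\}.$$
These are the fibres of a Borel set, and $\Sigma(T_ix)=M\Sigma(x)$.

They are also finite. For each $N$, only finitely many $c$ satisfy $|\operatorname{Av}_me(Q_c(m))|\ge1/N$, by Weyl's theorem and the standard estimate for complete exponential sums. So an infinite $\Sigma(x)$ would contain $N$ nonzero elements whose phases have pairwise correlations below $1/N$. The Cauchy–Schwarz inequality would give $\delta^2\le2/N$, which is false for large $N$.

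Thus $\Sigma$ is a phase family for $T_i$. By the Lusin–Novikov theorem, it is a countable union of graphs of Borel selections. There are countably many choices of $(k,\delta,\psi)$, and every frequency of $a_{i,x}$ belongs to one of the resulting sets $\Sigma(x)$. Proposition 7.2, applied to countably many tuples of selections, proves the claim.

By the ergodic theorem, $a_{i,x}^{[r]}(m)=(E_{\mathcal I(T_i^r)}f_i)(T_i^mx)$ almost everywhere. Lemma 7.3 now gives
$$L(f_1,\dots,f_\ell)=\lim_{r\to\infty}L\big(E_{\mathcal I(T_1^{r!})}f_1,\dots,E_{\mathcal I(T_\ell^{r!})}f_\ell\big)$$
almost everywhere. By martingale convergence, the right side equals $L(E_{\mathcal K_{\rm rat}(T_1)}f_1,\dots,E_{\mathcal K_{\rm rat}(T_\ell)}f_\ell)$. If the $T_i$ are totally ergodic, these factors are trivial. ∎

**Proof of Corollary B.** Choose $r$ such that
$$\|E_{\mathcal K_{\rm rat}(T_i)}1_A-E_{\mathcal I(T_i^r)}1_A\|_1<\frac{\varepsilon}{2\ell}\quad\text{for all }i.$$
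Choose $n_0$ with $r\mid p_i(n_0)$ for all $i$. The polynomials $p_i(n_0+rn)$ are independent, and their values are divisible by $r$. By Theorem A,
$$\operatorname{Av}_n\,\mu\Big(A\cap\bigcap_iT_i^{-p_i(n_0+rn)}A\Big)\ge\int1_A\prod_iE_{\mathcal I(T_i^r)}1_A\,d\mu-\frac\varepsilon2\ge\mu(A)^{\ell+1}-\frac\varepsilon2 .$$
The last step is Chu's inequality [Chu]: $\int f\prod_{i=1}^\ell E_{\mathcal Y_i}f\ge(\int f)^{\ell+1}$ for bounded $f\ge0$ and arbitrary σ-algebras $\mathcal Y_i$.

This lower bound holds along every Følner sequence. Hence the set in Corollary B meets every sufficiently large cube, and so it is syndetic. ∎
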